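\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{re}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{\bf Sharp stability thresholds for 3D Boussinesq equations with rotation near the Couette flow and vertical stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We study the 3D Boussinesq equations with rotation near the Couette flow and a stable vertical stratification, for every positive Bradshaw--Richardson number $B_\beta$. Let $\kappa$ be the ratio of the buoyancy frequency to $\sqrt{B_\beta}$. If $1/2<\kappa<2$ and $\kappa\ne1$, perturbations of size $\mathbf{Re}^{-1/2}$ obey uniform Sobolev bounds, enhanced dissipation and inviscid damping, and the uniform bounds fail for much larger perturbations. If $\kappa=1$, the sharp size is $\mathbf{Re}^{-1}$. For all other $\kappa$ we prove stability at the size $\mathbf{Re}^{-13/20}$. For $\kappa>2$, a parametric instability shows that in our norm the exponent cannot be lowered below $5/9$. The best previous exponent was $2/3$, with a logarithmic loss, for $B_\beta>1/4$ and $\kappa\neq1$.

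\section{Introduction}

In this paper we study the Boussinesq equations with rotation on $\mathbb T\times\mathbb R\times\mathbb T$,
\[
\p_tV+V\cdot\na V-\nu\Delta V+\na P+\beta\mathrm e_z\times V=\mathcal T\mathrm e_z,\qquad
\p_t\mathcal T+V\cdot\na\mathcal T=\nu\Delta\mathcal T,\qquad \na\cdot V=0 .
\]
Here $V$ is the velocity, $\mathcal T$ the temperature, $\beta$ the rotation rate and $\nu=\mathbf{Re}^{-1}\in(0,1]$. We perturb the steady state $V_s=(y,0,0)$, $\mathcal T_s=1+\alpha^2z$, where $\alpha>0$. The unknowns $u=V-V_s$ and $\theta=(\mathcal T_s-\mathcal T)/\alpha$ solve
\begin{equation}\label{sys}
\begin{cases}
\p_tu+y\p_xu-\nu\Delta u+\na p+\big((1-\beta)u^2,\ \beta u^1,\ \alpha\theta\big)=-u\cdot\na u,\\
\p_t\theta+y\p_x\theta-\nu\Delta\theta-\alpha u^3=-u\cdot\na\theta,\qquad \na\cdot u=0 .
\end{cases}
\end{equation}
We assume that the Bradshaw--Richardson number $B_\beta=\beta(\beta-1)$ is positive, and we put
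\[
\kappa=\alpha/\sqrt{B_\beta}.
\]
The frequencies of linear waves lie between $\alpha$ and $\sqrt{B_\beta}$. So there is no dispersion when $\kappa=1$, and three waves cannot resonate when $1/2<\kappa<2$ (a classical observation, see \cite{SW}).

\subsection{Background and motivation}

The threshold problem asks for the smallest $\gamma$ such that perturbations of size $\nu^\gamma$ are stable.

\subsubsection{Known results for the Navier--Stokes equations with or without rotation}
For the 3D Couette flow in Sobolev spaces, Bedrossian, Germain and Masmoudi \cite{BGM} proved $\gamma\le3/2$, and Wei and Zhang \cite{WZ} proved $\gamma\le1$. Rotation with $B_\beta>0$ removes the lift-up effect. Coti Zelati, Del Zotto and Widmayer \cite{CDW2} then reached $8/9$ for data with zero mean in $(x,z)$. Li, Sun, Wang, Wei and Zhang \cite{LSWZ} reached $5/6$ without that condition. For stratification along the shear direction, see \cite{CDW1}.

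\subsubsection{Vertical stratification}
For \eqref{sys} with $B_\beta>1/4$ and $\kappa\ne1$, Huang, Luo, Sun and Xu \cite{HLSX} obtained $14/15$ under integrability and mean conditions. The closest work to ours is by Huang, Luo, Sun, Wu and Xu \cite{H}. For the same parameters they proved stability for data of size $\nu^{2/3}(1+|\log\nu|)^{-1-a_0}$ in $H^{N+1}$, $N\ge4$, $0<a_0<1/2$. Yao used the linearized potential vorticity to treat the case $\beta=0$ \cite{Y1}, and to prove linear damping of both horizontal velocities when $B_\beta>0$ \cite{Y2}. In the physics literature this reduction appears in \cite{VY}. We know of no earlier lower bound for the threshold of \eqref{sys}.

\subsection{Summary of main results}

Let $W=(U,\Theta)(t,x,y,z)=(u,\theta)(t,x+ty,y,z)$ and $\na_L=(\p_x,\p_y-t\p_x,\p_z)$. We write $f_0$ for the $x$-average of $f$, and $f_{\ne}=f-f_0$. The linearized potential vorticity and the perturbation of Ertel's potential vorticity \cite{Er} are
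\[
q=\alpha(\curl_LU)^3-(\beta-1)\p_z\Theta,\qquad \Pi=q-\curl_LU\cdot\na_L\Theta .
\]

\begin{thm}[\textbf{Nonlinear stability}]\label{T1}
Let $\alpha>0$, $B_\beta>0$, let $N\ge4$ be an integer, and set
\[
\gamma=\begin{cases}1/2,& 1/2<\kappa<2,\ \kappa\ne1,\\ 13/20,&\kappa\le1/2\ \text{or}\ \kappa\ge2,\\ 1,&\kappa=1.\end{cases}
\]
There are $\delta,C>0$, depending only on $\alpha,\beta,N$, with the following property. If $W_{\rm in}\in H^{N+1}$, $\na\cdot u_{\rm in}=0$ and
\begin{equation}\label{data}
\|W_{\rm in}\|_{H^N}+\|\Pi_{\rm in}\|_{H^N}\le\ep\le\delta\nu^\gamma,
\end{equation}
then \eqref{sys} has a unique global strong solution, and it satisfies:

$(1)$ Global stability:
\begin{equation}\label{unif}
\|W\|_{L^\infty_tH^N}+\nu^{1/6}\|W_{\ne}\|_{L^2_tH^N}+\nu^{1/2}\|\na_LW\|_{L^2_tH^N}\le C\ep .
\end{equation}

$(2)$ Enhanced dissipation and inviscid damping:
\begin{equation}\label{decay}
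\|W_{\ne}(t)\|_{H^N}+\langle t\rangle\|(U^1_{\ne},U^2_{\ne})(t)\|_{H^{N-2}}\le C\ep e^{-\nu^{1/3}t}.
\end{equation}
\end{thm}

\begin{thm}[\textbf{Lower bounds}]\label{T2}
Let $\alpha>0$, $B_\beta>0$, $N\ge4$, $M\ge1$ and $s>0$. There is $c>0$ such that the following hold.

$(1)$ Let $\gamma_*=1/2$ if $\kappa\ne1$, and $\gamma_*=1$ if $\kappa=1$. Whenever $\nu^{\gamma_*}/c\le\ep\le c$, there are smooth data with $\|W_{\rm in}\|_{H^{N+1}}\le\ep$ and $\sup_t\|W(t)\|_{H^s}\ge M\ep$.

$(2)$ Let $\kappa>2$. Whenever $\nu^{5/9}/c\le\ep\le c$, there are smooth data with $\|W_{\rm in}\|_{H^N}+\|\Pi_{\rm in}\|_{H^N}\le\ep$ and $\sup_t\|W(t)\|_{H^N}\ge M\ep$, where $t$ ranges over the lifespan.
\end{thm}

\begin{re}
$(1)$ For small data the left side of \eqref{data} is $O(\|W_{\rm in}\|_{H^{N+1}})$. So theorem~\ref{T1} gives the stability and decay estimates of \cite[theorem 1.3]{H} with a smaller exponent for all parameters allowed there. It also covers $0<B_\beta\le1/4$ and $\kappa=1$. The auxiliary $H^{N+1}$ bound on the zero modes in \cite{H} is neither used nor claimed.

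$(2)$ For $1/2<\kappa<2$, the threshold for \eqref{unif} is determined up to a constant factor, whatever the Sobolev regularity of the data. Theorem~\ref{T2} concerns the failure of \eqref{unif}. It does not assert transition to turbulence.

$(3)$ For the other $\kappa$ we do not determine the threshold. In the norm \eqref{data} its exponent lies in $[1/2,13/20]$, and in $[5/9,13/20]$ if $\kappa>2$. We do not prove the bound $5/9$ for data measured in $H^{N+1}$.
\end{re}

\subsection{The improvement in the nonlinear estimates}

$(1)$ \textit{Nonzero modes.} As in \cite{Y2}, we split the linear flow into two waves and a stationary branch. We control the stationary branch by the \emph{nonlinear} quantity $\Pi$, which is transported up to viscous terms. When $1/2<\kappa<2$, every remaining large interaction oscillates in time, and a normal form \cite{Sh} removes it at the cost $\nu^{-1/2}$.

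$(2)$ \textit{Zero modes.} Following \cite{H}, we separate short and long times and use the null structure of the scattering of waves by the stationary branch. The new step is a bilinear space-time estimate for the nonlinear solution (lemma~\ref{kato}), of local smoothing type \cite{KPV}. When three waves can resonate, we apply the cubic correction of \cite{H} after a preliminary normal form. Only that step quotes an estimate from \cite{H}.

$(3)$ \textit{Lower bounds.} The first example scatters a wave to high frequency off a stationary flow, and is built by averaging as in \cite{Sc,EM}. The second is a transient parametric instability of a sheared wave. For triadic instability of plane internal waves, see \cite{BMP}.

Section~\ref{s2} introduces the function spaces, and section~\ref{s3} the good unknowns. Section~\ref{s4} reduces theorem~\ref{T1} to two propositions, which are proved in sections~\ref{s5} and \ref{s6}. Section~\ref{s7} proves theorem~\ref{T2}. The appendix contains two estimates for the dispersion relation.

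\section{Preliminaries}\label{s2}

\subsection{Notation}
Implicit constants depend only on $\alpha,\beta,N$, and a dot denotes $\p_t$. For $\xi=(k,\eta,l)$ put
\[
\eta_L=\eta-kt,\quad \xi_L=(k,\eta_L,l),\quad \rho=|\xi_L|,\quad \rho_h=|(k,\eta_L)|,\quad m=\frac{|k|}{\rho_h},\quad \mu=m^2+\frac{|kl|}{\rho^2}.
\]
Then $\mu\le2$ and $\int_{\mathbb R}\mu\,dt\le2\pi$. For a triad $\xi=\xi_1+\xi_2$, a subscript $1$ or $2$ on a symbol means evaluation at $\xi_1$ or $\xi_2$. We set
\[
R=\max(\rho,\rho_1,\rho_2),\quad r=\min(\rho,\rho_1,\rho_2),\quad \bar m=m+m_1+m_2,\quad d=\eta_{1,L}l-\eta_Ll_1 .
\]
Note that $R$ is at most the sum, and $|d|$ at most the product, of any two of $\rho,\rho_1,\rho_2$. For a kernel $g(t,\xi_1,\xi_2)$ we write
\[
\B_g(f_1,f_2)(\xi)=\int g\,f_1(\xi_1)f_2(\xi-\xi_1)\,d\xi_1,
\]
where the integral includes the sums over integer frequencies. The cutoff $\chi$ equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and is affine in between.

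\subsection{Functional spaces}
Let $t_*=\nu^{-1/2}$ and
\[
[\xi]=1+|\xi|+\nu^{1/3}t|k|,\qquad A=[\xi]^Ne^{\nu^{1/3}t\one_{k\ne0}},\qquad D^2=\mu+\nu\rho^2+\nu^{1/3}\one_{k\ne0}.
\]
With $n=\min([\xi_1],[\xi_2])$ we have $\rho\le\nu^{-1/3}[\xi]$ and $r\le\nu^{-1/3}n$. For functions of $(t,\xi)$ on $[0,T]$, define
\begin{align*}
\|f\|_\X&=\|Af\|_{L^\infty_tL^2_\xi}+\|\one_{t\le t_*}Af\|_{L^2_\xi L^\infty_t}+\|DAf\|_{L^2},\\
\|F\|_\Y&=\inf\big\{\|AF^1\|_{L^1_tL^2_\xi}+\|AF^2\|_{L^2_\xi L^1_t}+\|D^{-1}AF^3\|_{L^2}\big\}.
\end{align*}
Here $L^2=L^2_{t,\xi}$, and the infimum is over $F=F^1+F^2+F^3$ with $F^2=0$ for $t>t_*$. We call a kernel \emph{admissible} if it is a finite sum of kernels satisfying one of
\begin{gather}
|g|\lesssim\nu^{-\gamma}n^2\big(\nu R^2+\nu^{1/2}R\bar m+\nu^{1/3}\one_{(k_1,k_2)\ne0}\big),\label{A1}\\
g=0\ \text{ for }t>t_*,\qquad \int n^{-2}|g|\,dt\lesssim\nu^{-\gamma}.\label{A2}
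\end{gather}

\begin{lem}\label{prod}
$(1)$ If $|g|\lesssim n^2R$, then $\|A\B_g(f_1,f_2)\|_{L^2}\lesssim\nu^{-1/2}\|f_1\|_\X\|f_2\|_\X$. If also $|g|\lesssim n^2\nu^{-1/2}$, then $\|\B_g(f_1,f_2)\|_\X$ obeys the same bound.

$(2)$ If $|g|\lesssim n^2(D+D_1)$, then $\|\B_g(f_1,f_2)\|_\Y\lesssim\|f_1\|_\X\|Af_2\|_{L^2}$, and likewise with the indices exchanged.

$(3)$ If $g$ is admissible, then $\|\B_g(f_1,f_2)\|_\Y\lesssim\nu^{-\gamma}\|f_1\|_\X\|f_2\|_\X$.
\end{lem}
\begin{proof}
We have $A\lesssim n^{-N}A_1A_2$ and $n^{2-N}\le\langle\xi_1\rangle^{2-N}+\langle\xi_2\rangle^{2-N}$. Since $\langle\xi\rangle^{2-N}\in L^2_\xi$, the last kernel maps $L^2_\xi\times L^2_\xi$ to $L^2_\xi$. For (1), use $R\le\nu^{-1/2}(D_1+D_2)$ and $D\min(R,\nu^{-1/2})\lesssim R$. For (2), place the part with $D$ in $F^3$ and the part with $D_1$ in $F^1$. The bracket in \eqref{A1} is $O(DD_1+DD_2+D_1D_2)$, so (2) applies to it. For \eqref{A2}, integrate in time first and place the result in $F^2$.
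\end{proof}

\begin{lem}\label{lin}
If $\p_t|f|+\nu\rho^2|f|\le C\mu|f|+|F|$, then $\|f\|_\X\lesssim\|Af(0)\|_{L^2_\xi}+\|F\|_\Y$. The same holds on subintervals.
\end{lem}
\begin{proof}
We have $\dot A/A\le(N+1)\nu^{1/3}\one_{k\ne0}$. For $k\ne0$, we have $\nu\rho^2\ge(2N+4)\nu^{1/3}$ outside a time interval of length $O(\nu^{-1/3})$. Hence $\p_t(A|f|)+\frac12D^2A|f|\le\tilde\mu A|f|+A|F|$ with $\int\tilde\mu\,dt\lesssim1$. Multiply by $A|f|$, apply Gr\"onwall's inequality for each $\xi$, and integrate in $\xi$.
\end{proof}

\section{Good unknowns and interaction coefficients}\label{s3}

\subsection{Dynamics of a single mode}
Put $(\mathsf a,\mathsf b)=(k,\eta_L)/\rho_h$, $(\mathsf c,\mathsf s)=(\rho_h,l)/\rho$ and $h=\mathsf{ab}$. Then
\[
\dot{\mathsf a}=\mathsf a^2\mathsf b,\quad \dot{\mathsf b}=-\mathsf a^3,\quad \dot{\mathsf c}=-\mathsf{cs}^2h,\quad \dot{\mathsf s}=\mathsf{sc}^2h,\qquad |\mathsf{cs}h|+h^2+|\dot h|\lesssim\mu .
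\]
The components of $\widehat U$ in an orthonormal basis of $\xi_L^\perp$ are $K=(-\mathsf b,\mathsf a,0)\cdot\widehat U$ and $Q=(-\mathsf{sa},-\mathsf{sb},\mathsf c)\cdot\widehat U$. Without the viscous and nonlinear terms, \eqref{sys} reads
\[
\dot Q=-(\beta-2m^2)\mathsf sK-\alpha\mathsf c\widehat\Theta-\mathsf s^2hQ,\qquad \dot K=(\beta-1)\mathsf sQ+hK,\qquad \p_t\widehat\Theta=\alpha\mathsf cQ .
\]
Define
\begin{gather*}
\omega=(\alpha^2\mathsf c^2+B_\beta\mathsf s^2)^{1/2}\ge\omega_*:=\min(\alpha,\sqrt{B_\beta}),\qquad H=\beta\mathsf sK+\alpha\mathsf c\widehat\Theta+\mathsf s^2hQ,\\
\Gamma_\pm=Q\pm iH/\omega,\qquad \Gamma_0=\alpha\mathsf cK-(\beta-1)\mathsf s\widehat\Theta=\widehat q/(i\rho).
\end{gather*}
This linear flow conserves $\widehat q$. Up to errors $O(\mu)|\widehat W|$, it gives $\dot Q=-H$ and
\[
\dot H=\omega^2Q+\mathsf{cs}h(\beta\mathsf cK-\alpha\mathsf s\widehat\Theta).
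\]
The last term is itself $O(\mu)|\widehat W|$, and $|\dot\omega|\lesssim\mu$.

The map $(Q,K,\widehat\Theta)\mapsto(Q,H,\Gamma_0)$ has determinant $-\omega^2$. Hence $\Gamma_\sigma=S_\sigma\widehat W$ and $\widehat W=\sum_\sigma\Gamma_\sigma E_\sigma$, where $\sigma\in\{0,\pm1\}$. The vectors $S_\sigma$ and $E_\sigma$ are smooth algebraic functions of $(\mathsf a,\mathsf b,\mathsf c,\mathsf s)$, and $S_\sigma$ annihilates the pressure. Let $E^u_\sigma$ be the velocity part of $E_\sigma$, and put
\[
\LL_\sigma=\p_t+\nu\rho^2-i\sigma\omega,\qquad \Psi=\sigma_1\omega_1+\sigma_2\omega_2-\sigma\omega .
\]
The full system becomes
\begin{equation}\label{eqG}
\LL_\sigma\Gamma_\sigma=\mathcal R_\sigma\widehat W+\sum_{\sigma_1,\sigma_2}\B_b(\Gamma_{\sigma_1},\Gamma_{\sigma_2}),\qquad
b=-i\big(E^u_{\sigma_1}(\xi_1)\cdot\xi_{2,L}\big)S_\sigma(\xi)E_{\sigma_2}(\xi_2),
\end{equation}
with $|\mathcal R_\pm|\lesssim\mu$ and $|\mathcal R_0|\lesssim m$. Incompressibility and the formulas above give
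\begin{equation}\label{bb}
|b|\lesssim\min(\rho,\rho_2),\qquad |\dot b|\lesssim R\bar m,\qquad |\dot\Psi|\lesssim\bar m,\qquad |b|\lesssim R\bar m\ \text{ if }\sigma_1=0 .
\end{equation}
The last bound holds because $E_0^u$ is parallel to $(-\mathsf b,\mathsf a,0)$ and $|k_2|\le m_2\rho_2$.

\subsection{Analysis of the zero modes}
For $k=0$ we write $\xi=(\eta,l)$ and $e=(l,-\eta)/\rho$. Let $v=(U_0^2,U_0^3)$, $\zeta=(U_0^1/(\beta-1),\Theta_0/\alpha)$ and $\M=\operatorname{diag}(B_\beta,\alpha^2)$. Apart from the forcing by nonzero modes,
\begin{equation}\label{zero}
(\p_t+v\cdot\na-\nu\Delta)v+\na p=-\M\zeta,\qquad(\p_t+v\cdot\na-\nu\Delta)\zeta=v,\qquad\na\cdot v=0 .
\end{equation}
Up to the factors $-\operatorname{sgn}\eta$ and $-\alpha(\beta-1)$, which we drop when dealing with \eqref{zero},
\begin{equation}\label{amp}
\Gamma_\pm=e\cdot\big(\widehat v\pm i\M\widehat\zeta/\omega\big),\quad \Gamma_0=\xi\cdot\widehat\zeta/\rho,\quad
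\omega=\Omega(\eta/l),\quad \Omega(s):=\Big(\frac{\alpha^2s^2+B_\beta}{1+s^2}\Big)^{1/2}.
\end{equation}
These are multiples of the amplitudes in \cite{H}. A wave of amplitude $\Gamma_\sigma$ has $\widehat v=\Gamma_\sigma e/2$ and $\widehat\zeta=\widehat v/(i\sigma\omega)$. The stationary branch has $v=0$ and $\zeta=\M^{-1}\na\phi$, where $\phi$ is real and $|\widehat\phi|\asymp|\Gamma_0|/\rho$. Substitution gives, for $\sigma_1\ne0$,
\begin{align}
b&=-\frac i4(e_1\cdot\xi)\Big(e\cdot e_2+\frac{e\cdot\M e_2}{\sigma\sigma_2\omega\omega_2}\Big)&&(\sigma\ne0,\ \sigma_2\ne0),\label{www}\\
b&=-\frac{(e_1\cdot\xi)(e_2\cdot\xi)}{8\rho\,\sigma_1\sigma_2\omega_1\omega_2}\,\Psi&&(\sigma=0,\ \sigma_2\ne0),\label{ww0}\\
b\,\Gamma_0(\xi_2)&=\frac{i\sigma d^2}{2\omega\rho\rho_1}\,\widehat\phi(\xi_2)&&(\sigma\ne0,\ \sigma_2=0).\label{w0w}
\end{align}
In \eqref{ww0} the kernel has been symmetrized in the two inputs.

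\begin{lem}\label{near}
For any triad with $\sigma_1\ne0$ and $|\Psi|\le\omega_*/2$, one has $|b|\lesssim|d|/R+R\bar m\le r+R\bar m$.
\end{lem}
\begin{proof}
We may assume that $\bar m$ is small. Replacing $\xi_L$ by $(0,\eta_L,l)$ changes $(\mathsf a,\mathsf b,\mathsf c,\mathsf s)$ by $O(m)$. So $|E^u_{\sigma_1}(\xi_1)\cdot\xi_{2,L}|\lesssim|d|/\rho_1+R\bar m$.

The sine of the angle between $(\eta_L,l)$ and $(\eta_{2,L},l_2)$ is comparable to $\lambda=|d|/(\rho\rho_2)$. We claim that $|S_\sigma(\xi)E_{\sigma_2}(\xi_2)|\lesssim\lambda+\bar m$. If $\sigma\ne\sigma_2$, this holds because $S_\sigma E_{\sigma_2}=0$ for parallel frequencies. If $\sigma=\sigma_2$, it holds because $\omega_*/2\le|\omega-\omega_2|\lesssim\lambda+\bar m$. Finally, $d^2/(\rho\rho_1\rho_2)\le|d|/R\le r$.
\end{proof}

\subsection{The potential vorticity}
The absolute vorticity is $\curl u+(\beta-1)\mathrm e_z$, and $\na\mathcal T/\alpha=\alpha\mathrm e_z-\na\theta$. Their scalar product is $\alpha(\beta-1)+\Pi$. Ertel's computation, with the viscous terms kept, gives
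\[
(\p_t+U\cdot\na_L-\nu\Delta_L)\Pi=2\nu\sum_j\p^L_j\curl_LU\cdot\na_L\p_j^L\Theta .
\]
We measure $\Pi$ with the weight $w=\nu^{1/6}+\langle k,l\rangle^{-1}$, for which $w/w_2\lesssim n$. Thus
\begin{equation}\label{eqP}
\LL_0(w\widehat\Pi)=\sum_{\sigma_1}\B_{b^\Pi}(\Gamma_{\sigma_1},w\widehat\Pi)+\B_{\mathcal V}(\widehat U,\widehat\Theta),\qquad b^\Pi=-i\frac{w}{w_2}E^u_{\sigma_1}(\xi_1)\cdot\xi_{2,L},
\end{equation}
where $|\mathcal V|\lesssim\nu w\rho_1\rho_2|\xi_{1,L}\times\xi_{2,L}|$. The kernel $b^\Pi$ obeys the bounds \eqref{bb} on $b$, with an extra factor $n$.

Suppose that $n=[\xi_1]$, the other case being symmetric. The cross product equals $\xi_{1,L}\times\xi_L$. Its length is at most $\rho_1\rho$, and also at most $|(k_1,l_1)|\rho+\rho_1|(k,l)|$. Since $\rho_1\le\nu^{-1/3}n$, we get $w|\xi_{1,L}\times\xi_L|\lesssim\nu^{-1/6}n\rho+\rho_1$ and
\[
|\mathcal V|\lesssim\nu^{1/2}n^2\rho\rho_2+\nu^{2/3}n\rho_1\rho_2 .
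\]
Therefore
\begin{equation}\label{V}
|\mathcal V|\lesssim\nu^{1/2}n^2R^2\qquad\text{and}\qquad|\mathcal V|\lesssim n^2R(1+\nu^{1/2}\rho).
\end{equation}

\section{The proof of theorem \ref{T1}}\label{s4}

For a smooth solution on $[0,T]$ with data \eqref{data}, put $\E=\|\widehat W\|_\X+\|w\widehat\Pi\|_\X$. In this section and the next two, we make the bootstrap assumption
\begin{equation}\label{boot}
\E\le\delta_0\nu^\gamma,
\end{equation}
where $\delta_0\le1$ is a small constant depending on $\alpha,\beta,N$.

\begin{pro}\label{P0}
If $T>t_*$, then $\|\one_{k=0}\one_{t\ge t_*}\widehat W\|_\X^2\lesssim\|W_0(t_*)\|_{H^N}^2+\nu^{-\gamma}\E^3$.
\end{pro}

\begin{pro}\label{P1}
Let $\mathcal O=\{k\ne0\}\cup\{t\le t_*\}$. Then $\|w\widehat\Pi\|_\X+\|\one_{\mathcal O}\widehat W\|_\X\lesssim\ep+\nu^{-\gamma}\E^2$.
\end{pro}

\begin{proof}[Proof of theorem \ref{T1}]
By approximation we may take the data in $H^\infty$. Standard local theory gives a unique smooth solution, which continues as long as $\|W\|_{H^N}$ stays bounded. The quantity $\E$ is continuous in $T$, and is $O(\ep)$ at $T=0$. The two propositions give $\E^2\lesssim\ep^2+\nu^{-\gamma}\E^3$ under \eqref{boot}. For small $\delta$, continuity yields $\E\le C\ep$ for all $T$. This gives \eqref{unif} and the first bound in \eqref{decay}.

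For $k\ne0$, incompressibility and the definition of $q$ give $\rho_h|(\widehat U^1,\widehat U^2)|\lesssim|\widehat q|+|l||\widehat W|$. Also $\langle t\rangle\lesssim\langle\xi\rangle\rho_h$. So it remains to bound $q_{\ne}$ in $H^{N-1}$. We have $|\widehat\Pi|\lesssim\langle\xi\rangle|w\widehat\Pi|$. The quadratic term $q-\Pi$ has a kernel bounded by $|\xi_{1,L}\times\xi_{2,L}|\lesssim\nu^{-1/3}[\xi_1][\xi_2]$. Hence $\|q_{\ne}(t)\|_{H^{N-1}}\lesssim(\E+\nu^{-1/3}\E^2)e^{-\nu^{1/3}t}$.
\end{proof}

Both propositions use the following identity, which is the product rule:
\begin{equation}\label{NF}
\begin{aligned}
\B_{i\Psi g}(f_1,f_2)={}&\LL_\sigma\B_g(f_1,f_2)-\B_g(\LL_{\sigma_1}f_1,f_2)-\B_g(f_1,\LL_{\sigma_2}f_2)\\
&-\B_{\dot g+\nu(\rho^2-\rho_1^2-\rho_2^2)g}(f_1,f_2).
\end{aligned}
\end{equation}

\begin{lem}\label{nf}
For $j=1,2$, let $f_j=\Gamma_{\sigma_j}$, or let $f_j=w\widehat\Pi$ and $\sigma_j=0$. If $|g|\lesssim nR$ and $|\dot g|\lesssim nR\bar m$, then $\B_{i\Psi g}(f_1,f_2)=\LL_\sigma G+F$ with
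\[
\|G\|_\X+\|AG\|_{L^2}+\|F\|_\Y\lesssim\nu^{-\gamma}\E^2 .
\]
\end{lem}
\begin{proof}
Where $R\ge\nu^{-1/2}$, the kernel $\Psi g$ satisfies \eqref{A1}. So we may replace $g$ by $g\chi(\nu^{1/2}R)$, which obeys the same hypotheses. Take $G=\B_g(f_1,f_2)$ and use lemma~\ref{prod}(1).

The last kernel in \eqref{NF} satisfies \eqref{A1}. By \eqref{eqG}, \eqref{eqP}, \eqref{V} and lemma~\ref{prod}(1),
\[
\|\one_{\rho\le2\nu^{-1/2}}A\LL_{\sigma_j}f_j\|_{L^2}\lesssim\E+\nu^{-1/2}\E^2\lesssim\E .
\]
Since $R\le\nu^{-1/2}(D+D_j)$ for $j=1,2$, lemma~\ref{prod}(2) bounds the two middle terms of \eqref{NF}.
\end{proof}

\section{Energy estimates on $U_0$ and $\Theta_0$}\label{s5}

In this section we prove proposition~\ref{P0}. All norms are taken over $[t_*,T]$ and $k=0$, and we write $\|f\|_{H^s}=\|\langle\xi\rangle^sf\|_{L^2_\xi}$. The nonzero modes contribute a forcing whose norm in $L^1H^N\cap L^2H^N$ is
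\[
O\big(\nu^{-2/3}e^{-2\nu^{-1/6}}\E^2\big)=O(\nu\E^2).
\]
This is acceptable in every estimate below, and we do not mention it again.

The remaining kernels are independent of time. They vanish unless $\sigma_1\ne0$ and at least two of $l,l_1,l_2$ are nonzero. So we may assume $R\ge1$. Lemma~\ref{prod}(1) gives
\begin{equation}\label{LG}
\|\LL_\sigma\Gamma_\sigma\|_{L^2H^N}\lesssim\nu^{-1/2}\E^2 .
\end{equation}
If $\kappa=1$, then $\gamma=1$ and $|b|\lesssim R^2$ satisfies \eqref{A1}. Lemma~\ref{lin} then finishes the proof in that case.

\subsection{The case $1/2<\kappa<2$, $\kappa\ne1$}
Three-wave phases are bounded away from zero. Together with \eqref{ww0}, this shows that $|b|\lesssim R|\Psi|$ for every kernel except the one with $\sigma_1=\sigma\ne0$ and $\sigma_2=0$. Call that kernel $b_*$, and put $d'=\eta_1l+\eta l_1$. By \eqref{w0w} and \eqref{amp},
\[
|b_*|\asymp\frac{d^2}{\rho\rho_1\rho_2}\le r,\qquad |\Psi|\asymp\frac{|dd'|}{(\rho\rho_1)^2}.
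\]
Let $\Sigma=\{|d'|<|d|/2\}$, $\ell=\min(|\eta|,|l|)$ and $\varkappa=\min(1,\ell)$.

On $\Sigma$, the numbers $\eta_1l$ and $\eta l_1$ are nonzero, comparable and of opposite signs. Hence $\eta\eta_1<0$ or $ll_1<0$, and
\begin{equation}\label{on}
\rho,\rho_1\ge1,\qquad \ell,\ell_1\le\rho_2,\qquad |d|\lesssim\rho\ell_1\qquad\text{on }\Sigma .
\end{equation}
In the complement,
\begin{equation}\label{off}
\rho_2|b_*|\lesssim R^2|\Psi|,\qquad \varkappa|b_*|\lesssim R^2|\Psi|\qquad\text{off }\Sigma .
\end{equation}
The first bound is immediate, and it implies the second when $\rho_2\ge1$. If $\rho_2<1$, then $l=l_1$, $|d|=|l|\rho_2$ and $2|\eta l|\le|d|+|d'|\le3|d'|$. This gives $|\eta||b_*|\lesssim\rho\rho_1|\Psi|$.

\begin{lem}\label{kato}
Let $\mathcal K$ be the supremum of $\|\B_g(\Gamma_\sigma,\Gamma_0)\|_{L^2H^{N-2}}$ over $\sigma=\pm1$ and all time-independent kernels with $|g|\le\one_\Sigma\,d^2/(\rho\rho_1)$. Then $\mathcal K\lesssim\E^2$.
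\end{lem}
\begin{proof}
Since $|g|\le\rho\rho_1$ and $T<\infty$, the number $\mathcal K$ is finite.

\textit{Step 1: Corrected amplitudes.} We construct $a_\pm=\varkappa\Gamma_\pm-G_\pm$ and $a_0=\Gamma_0-G_0$ such that, for all three $\sigma$,
\begin{equation}\label{corr}
\|G_\sigma\|_\X+\|G_\sigma\|_{L^2H^{N-1}}\lesssim\E,\qquad \|(\p_t-i\sigma\omega)a_\sigma\|_{L^2H^{N-2}}\lesssim\nu^{1/2}\E+\mathcal K .
\end{equation}
By \eqref{on}, the kernel $\varkappa b_*\one_\Sigma$ contributes $O(\mathcal K)$. By \eqref{off}, every other kernel $\tilde b$ in the equations for $\varkappa\Gamma_\pm$ and $\Gamma_0$ satisfies $|\tilde b|\lesssim\min(R,R^2|\Psi|)$.

Apply \eqref{NF} with $g=\tilde b\one_{R\le\nu^{-1/4}}/(i\Psi)$, and let $G_\sigma$ be the sum of the terms $\B_g$. We have $|g|\lesssim\min(R^2,\nu^{-1/2})$, which gives the first bound in \eqref{corr}. The kernels $\tilde b\one_{R>\nu^{-1/4}}$ and $\nu R^2g$ are $O(\nu^{1/2}R^3)$, so they contribute $O(\E^2)$ in $L^2H^{N-2}$. The middle terms of \eqref{NF} do too, by $|g|\lesssim R^2$ and \eqref{LG}. Finally, $\|\nu\rho^2a_\sigma\|_{L^2H^{N-2}}\lesssim\nu^{1/2}\E$.

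\textit{Step 2: Reduction.} Take $g$ as in the statement and put $g'=g/\varkappa_1$. Then
\[
\B_g(\Gamma_\sigma,\Gamma_0)=\B_{g'}(a_\sigma,a_0)+\B_{g'}(G_\sigma,\Gamma_0)+\B_{g'}(a_\sigma,G_0).
\]
By \eqref{on}, $|g'|\lesssim\rho n\ell_1/\rho_1\le\rho n$. So $\B_{g'}$ maps $H^{N-1}\times H^{N-1}$ to $H^{N-2}$, and the last two terms are $O(\E^2)$ in $L^2H^{N-2}$. Moreover $|\p_\eta\omega_1|\asymp|\eta_1|l_1^2/\rho_1^4\gtrsim\ell_1^2/\rho_1^3$. Hence
\begin{equation}\label{gv}
|g'|\,|\p_\eta\omega_1|^{-1/2}\lesssim\rho R^{1/2}n .
\end{equation}

\textit{Step 3: The space-time estimate.} Fix $\xi$, $l_1$ and the sign of $\eta_1$, so that $\omega_1$ is monotone in $\eta_1$. Put $\psi(t,\eta_1)=g'a_\sigma(\xi_1)a_0(\xi_2)$ and
\[
\Phi(t,\tau)=\int e^{i(\tau-t)\sigma\omega_1}\psi(t,\eta_1)\,d\eta_1,\qquad \|\psi\|_*^2=\int\frac{|\psi|^2}{|\p_\eta\omega_1|}\,d\eta_1 .
\]
Plancherel's theorem in $\tau$ gives $\|\Phi(t,\cdot)\|_{L^2}^2=2\pi\|\psi\|_*^2$. The same holds for $\p_t\Phi$ and $(\p_t-i\sigma\omega_1)\psi$. For $\tau\in[t_*,T]$,
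\[
|\Phi(\tau,\tau)|^2\le|\Phi(t_*,\tau)|^2+2\int_{t_*}^T|\Phi||\p_t\Phi|(t,\tau)\,dt .
\]
Integrating in $\tau$, we find that for every $\Lambda>0$,
\[
\int_{t_*}^T\Big|\int\psi\,d\eta_1\Big|^2dt\lesssim\|\psi(t_*)\|_*^2+\int_{t_*}^T\Big(\Lambda\|\psi\|_*^2+\Lambda^{-1}\|(\p_t-i\sigma\omega_1)\psi\|_*^2\Big)dt .
\]
We choose $\Lambda=\nu\rho^3$ and sum over $l_1$ by Cauchy--Schwarz with the weight $\min(\langle l_1\rangle,\langle l_2\rangle)\lesssim n$. Then we multiply by $\rho^{2N-4}$ and integrate in $\xi$.

By \eqref{gv}, the three terms are bounded by squared $L^2(d\xi_1d\xi_2)$ norms of products of a function of $\xi_1$ and a function of $\xi_2$. The respective weights are
\[
R^Nn^2,\qquad \nu^{1/2}R^{N+1}n^2,\qquad \nu^{-1/2}R^{N-2}n^2 .
\]
These norms factor, because $R^sn^2\lesssim\langle\xi_1\rangle^s\langle\xi_2\rangle^s$ for $s\ge2$, and $R\le\rho_1+\rho_2$. By \eqref{corr},
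\[
\mathcal K\lesssim\E^2+\nu^{-1/2}\E\,(\nu^{1/2}\E+\mathcal K).
\]
The term with $\mathcal K$ is absorbed by \eqref{boot}.
\end{proof}

We now complete the proof in this case. Lemmas~\ref{nf} and \ref{lin} bound $\Gamma_0$ directly. For $\sigma=\pm1$, let $L=\langle\xi\rangle^{2N}$ and split
\[
b_*=b'+b'',\qquad b'=b_*\frac{L-L_1}{L+L_1},\qquad b''=b_*\frac{2L_1}{L+L_1}.
\]
By \eqref{w0w}, $\omega Lb''\Gamma_0(\xi_2)$ is $i\widehat\phi(\xi-\xi_1)$ times a real function that is symmetric in $(\xi,\xi_1)$. Since $\phi$ is real,
\begin{equation}\label{skew}
\operatorname{Re}\int\omega L\,\overline{\Gamma_\sigma}\,\B_{b''}(\Gamma_\sigma,\Gamma_0)\,d\xi=0 .
\end{equation}
Next, $|b'|\lesssim|b_*|\rho_2/R$. Off $\Sigma$ this is $O(R|\Psi|)$ by \eqref{off}, so lemma~\ref{nf} applies. On $\Sigma$ we have $\rho|b'|\lesssim d^2/(\rho\rho_1)$. So this part has $\Y$ norm $O(\nu^{-1/2}\mathcal K)=O(\nu^{-1/2}\E^2)$. Altogether,
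\[
\LL_\sigma(\Gamma_\sigma-G)=F+\B_{b''}(\Gamma_\sigma,\Gamma_0),\qquad \|G\|_\X+\|G\|_{L^2H^N}+\|F\|_\Y\lesssim\nu^{-1/2}\E^2 .
\]
Pair this equation with $\omega L\overline{(\Gamma_\sigma-G)}$ and use \eqref{skew}. The time integral of the right side is bounded by
\[
C\E\|F\|_\Y+C\|G\|_{L^2H^N}\|\B_{b''}(\Gamma_\sigma,\Gamma_0)\|_{L^2H^N}\lesssim\nu^{-1/2}\E^3 .
\]
This proves proposition~\ref{P0} for $\gamma=1/2$.

\subsection{The case $\kappa\notin(1/2,2)$}
Now $\gamma=13/20$. For a kernel $c$, write $\mathcal I_c(f_1,f_2,f)=\int\B_c(f_1,f_2)\bar f\,d\xi$. We use the following result.

\begin{lem}[{\cite[lemmas 5.4--5.6, 5.8 and B.1]{H}}]\label{cite}
Let $\kappa\ne1$. There are time-independent weights $L_\sigma\asymp\langle\xi\rangle^{2N}$ and kernels $c=c_{\sigma\sigma_1\sigma_2}$, vanishing for $R<1$, with the following properties. The quadratic terms of \eqref{zero} contribute $\operatorname{Re}\sum\mathcal I_c(\Gamma_{\sigma_1},\Gamma_{\sigma_2},\Gamma_\sigma)$ to $\frac d{dt}\sum_\sigma\int L_\sigma|\Gamma_\sigma|^2$. For all $\tau>0$ and $f_1,f_2,f\ge0$,
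\[
\mathcal I_{|c|}(f_1,f_2,f)+\tau^{-1/2}\,\mathcal I_{R^{-2}|c|\one_{|\Psi|\le\tau R}}(f_1,f_2,f)\lesssim\|f_1\|_{H^N}\|f_2\|_{H^N}\|f\|_{H^N}.
\]
\end{lem}

In \cite{H} the two bounds appear as $|c|\lesssim r\langle R\rangle^{2N}$ and as an estimate on each dyadic block $(r,R)$ with the summable factor $\sqrt{r(1+r)}\langle r\rangle^{-N}$. We have summed over the blocks. The standing assumption $B_\beta>1/4$ there is no restriction. Indeed, multiplying $\alpha$ and $\sqrt{B_\beta}$ by a common constant leaves their coefficients unchanged and multiplies $\Psi$ by that constant.

A dyadic sum in $\tau$ also gives
\begin{equation}\label{far}
\mathcal I_{|c|(R|\Psi|)^{-1}\one_{|\Psi|>\tau R}}(f_1,f_2,f)\lesssim\tau^{-1/2}\|f_1\|_{H^N}\|f_2\|_{H^N}\|f\|_{H^N}.
\end{equation}
It suffices to show that $\int_{t_*}^t\mathcal I_c(\Gamma_{\sigma_1},\Gamma_{\sigma_2},\Gamma_\sigma)=O(\nu^{-13/20}\E^3)$ for all $t\le T$. Put
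\[
\vartheta=\nu^{3/10},\qquad R_0=\nu^{-7/40},\qquad \tau=\nu^{7/10}.
\]
We use repeatedly that $R^2\lesssim\rho\rho_1+\rho\rho_2+\rho_1\rho_2$. The region $R>R_0$ contributes $O(R_0^{-2}\nu^{-1}\E^3)$, as required. So we restrict $c$ to $R\le R_0$.

\textit{Step 1: A preliminary normal form.} We claim that
\begin{equation}\label{sm}
\|\B_{b\one_{|\Psi|\le\vartheta}}(\Gamma_{\sigma_1},\Gamma_{\sigma_2})\|_{L^2H^N}\lesssim\vartheta^{1/6}\nu^{-1/2}\E^2\le\nu^{1/5}\E .
\end{equation}
This is trivial if $\vartheta>\omega_*/2$. Otherwise $|b|\lesssim n$ by lemma~\ref{near}. At least two members of the triad are waves, and at least two have a nonzero $z$-frequency. So some member $j$ has both properties. Write $n\le n(\rho_1+\rho_2)/\rho_j$ and apply lemma~\ref{str} by duality. The factor $n^{1-N}$ makes the sum over $l_1,l_2$ converge, and \eqref{sm} follows.

Now apply \eqref{NF} with $g=b\one_{|\Psi|>\vartheta}\one_{\rho\le R_0}/(i\Psi)$. Let $G_\sigma$ be the sum of the terms $\B_g$, and put $a_\sigma=\one_{\rho\le R_0}\Gamma_\sigma-G_\sigma$. Since $|g|\lesssim\rho/\vartheta\le\nu^{-19/40}$,
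\[
\|G_\sigma\|_\X\lesssim\E,\qquad \|G_\sigma\|_{L^2H^N}\lesssim\vartheta^{-1}\nu^{-1/2}\E^2\le\nu^{-3/20}\E .
\]
By \eqref{LG}, the middle terms of \eqref{NF} are $O(\nu^{-39/40}\E^3)=O(\nu^{13/40}\E)$ in $L^2H^N$. Since $R\lesssim nR_0$ on the support of $g$, we have $\nu R^2|g|\lesssim\nu^{7/20}nR$. This kernel contributes $O(\nu^{1/2}\E)$. Also $\|\nu\rho^2a_\sigma\|_{L^2H^N}\lesssim\nu^{1/2}R_0\E=\nu^{13/40}\E$. Together with \eqref{sm},
\begin{equation}\label{slow}
\|(\p_t-i\sigma\omega)a_\sigma\|_{L^2H^N}\lesssim\nu^{1/5}\E .
\end{equation}

\textit{Step 2: The cubic term.} We replace each $\Gamma$ in $\mathcal I_c$ by the corresponding $a$. In each error term we use $1\le R$ to put one derivative on a factor other than $G$. The error is $O(\nu^{-3/20}\E\cdot\nu^{-1/2}\E^2)$.

The region $|\Psi|\le\tau R$ contributes $O(\tau^{1/2}\nu^{-1}\E^3)$ by lemma~\ref{cite}. In the region $|\Psi|>\tau R$ we divide by $i\Psi$, integrate by parts in time, and use \eqref{far}. The boundary terms are $O(R_0\tau^{-1/2}\E^3)$. In each of the other terms one factor is bounded by \eqref{slow}, and we put the derivative $R$ on one of the other two factors. This gives $O(\tau^{-1/2}\nu^{1/5}\nu^{-1/2}\E^3)$.

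All these quantities are $O(\nu^{-13/20}\E^3)$. Proposition~\ref{P0} is proved.

\section{Estimates on $\Pi$ and the nonzero modes}\label{s6}

In this section we prove proposition~\ref{P1}.

\subsection{The potential vorticity and the stationary branch}
In \eqref{eqP}, the kernel $\mathcal V$ satisfies \eqref{A1} by \eqref{V}. So does $b^\Pi$ when $\sigma_1=0$. When $\sigma_1\ne0$, the phase is $\sigma_1\omega_1$, and lemma~\ref{nf} applies. Lemma~\ref{lin} gives the required bound for $w\widehat\Pi$.

Let $J=\widehat q-\widehat\Pi$. Its kernel is bounded by $|\xi_{1,L}\times\xi_{2,L}|\le\rho\min(\rho_1,\rho_2)$, and $\min(\rho_1,\rho_2)\le\min(R,\nu^{-1/3}n)$. By lemma~\ref{prod}(1),
\begin{equation}\label{J}
\|J/\rho\|_\X\lesssim\nu^{-1/2}\E^2,\qquad \|AJ\|_{L^2}\lesssim\nu^{-5/6}\E^2 .
\end{equation}
For $\rho\ge1$ we have $|\Gamma_0|\lesssim|w\widehat\Pi|+|J|/\rho$. For $\rho<1$ we have $k=l=0$, $\mathcal R_0=0$ and $|b|\lesssim1$. Then $b\one_{t\le t_*}$ satisfies \eqref{A2}. Hence
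\begin{equation}\label{G0}
\|\one_{\mathcal O}\Gamma_0\|_\X\lesssim\ep+\nu^{-\gamma}\E^2 .
\end{equation}

\subsection{The waves}
Let $\sigma=\pm1$. It suffices to write each quadratic term of \eqref{eqG}, on $\mathcal O$, in the form
\begin{equation}\label{goal}
\LL_\sigma G+F,\qquad \|G\|_\X+\|F\|_\Y\lesssim\nu^{-\gamma}\E^2 .
\end{equation}
Indeed, let $G_\pm$ be the total corrections and $f=(\Gamma_+-G_+,\Gamma_--G_-)$. Then $|\mathcal R_\pm\widehat W|\lesssim\mu(|f|+|G_+|+|G_-|+|\Gamma_0|)$, and multiplication by $\mu$ maps $\X$ to $\Y$. So lemma~\ref{lin} and \eqref{G0} conclude the proof.

If $\sigma_1=0$, the kernel is admissible by \eqref{bb}. Let $\sigma_1\ne0$. Fix $c_0\in(0,\omega_*/4)$, so small that all three-wave phases exceed $2c_0$ in modulus when $1/2<\kappa<2$. Lemma~\ref{nf} handles $b(1-\chi(\Psi/c_0))$. For $b_0=b\chi(\Psi/c_0)$ there are three cases.

\textit{Case I: $k_1=k_2=0$.} Only $t\le t_*$ is relevant, and $|b_0|\lesssim n$ by lemma~\ref{near}. So \eqref{A2} holds.

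\textit{Case II: $(k_1,k_2)\ne0$ and $\sigma_2=0$.} Here
\[
|b_0\Gamma_0(\xi_2)|\lesssim|\widehat q(\xi_2)|\le\nu^{-1/6}|w\widehat\Pi(\xi_2)|+|J(\xi_2)| .
\]
The constant kernel $\nu^{-1/6}$ satisfies \eqref{A1}. One of $k,k_1$ is nonzero, so $1\le\nu^{-1/6}(D+D_1)$. By lemma~\ref{prod}(2) and \eqref{J}, the term with $J$ has $\Y$ norm $O(\nu^{-1}\E^3)=O(\nu^{-1/2}\E^2)$.

\textit{Case III: $(k_1,k_2)\ne0$ and $\sigma_2\ne0$.} If $1/2<\kappa<2$, then $b_0=0$ and the proof is complete. The other $\kappa$ are treated next.

\subsection{Three-wave resonances}
Now $\gamma=13/20$. Put $\vartheta=\nu^{3/10}$, $R_1=\nu^{-7/20}$ and $b_1=b_0\chi(R/R_1)\chi(2t/t_*)$.

The kernel $b_0-b_1$ satisfies \eqref{A1}. If $R\ge R_1$, this follows from $R\le\nu^{1-\gamma}R^2$. If $t\ge t_*/2$, choose $j$ with $n=[\xi_j]$. Either $k_j=0$ and $\rho_j\le n$, or $n\gtrsim\nu^{-1/6}$. In both cases $r\lesssim\nu^{-1/6}n^2$, and lemma~\ref{near} applies.

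\textit{The part $|\Psi|\ge\vartheta$.} Use \eqref{NF} with $g=b_1(1-\chi(\Psi/\vartheta))/(i\Psi)$. Then $|g|\lesssim R/\vartheta\lesssim\nu^{-\gamma}$, and $g=0$ for $t\ge t_*$. Since $D\lesssim\sqrt\mu+D_1+D_2$ and $\int\mu\,dt\lesssim1$, the term $G=\B_g(\Gamma_{\sigma_1},\Gamma_{\sigma_2})$ satisfies $\|G\|_\X\lesssim\nu^{-\gamma}\E^2$. The kernel $\nu R^2g$ satisfies \eqref{A1}.

The real and imaginary parts of $g$ are continuous semialgebraic functions of $t$ of bounded complexity. So they have boundedly many intervals of monotonicity, and $\dot g$ satisfies \eqref{A2}.

In the middle terms of \eqref{NF}, the linear part of $\LL_{\sigma_j}\Gamma_{\sigma_j}$ gives a kernel $O(\mu_j|g|)$, which satisfies \eqref{A2}. By lemma~\ref{prod}(1),(2), the quadratic part contributes $O(\vartheta^{-1}\nu^{-1}\E^3)=O(\nu^{-\gamma}\E^2)$. This proves \eqref{goal} for this part.

\textit{The part $|\Psi|\le2\vartheta$.} By lemma~\ref{near}, it remains to show that
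\[
g=\frac{|d|}R\,\one_{\{|\Psi|\le2\vartheta,\ R\le2R_1,\ t\le t_*\}}
\]
is admissible. By symmetry we consider only the times at which $n=[\xi_1]$. Then $|d|/R\le n+\nu^{-1/3}n|l|/R$. The bound \eqref{A1} holds in each of the following situations:
\begin{itemize}
\item $k_1=0$ or $l=0$, since then $g\le n$;
\item $r\le n/\vartheta$, since $g\le r$ and $\vartheta^{-1}\le\nu^{1/3-\gamma}$;
\item $\bar m^2\ge\vartheta$, since then $g\le\vartheta^{-1/2}R\bar m=\nu^{1/2-\gamma}R\bar m$.
\end{itemize}
Outside these situations, $\omega_1=\alpha+O(\vartheta)$. Also $\xi_{2,L}=(k_2,\eta-k_2t,l)+O(n)$. Therefore $|\Psi|\le2\vartheta$ implies
\[
\Big|\sigma_1\alpha+\sigma_2\Omega\Big(\frac{\eta-k_2t}l\Big)-\sigma\Omega\Big(\frac{\eta-kt}l\Big)\Big|\lesssim\vartheta .
\]
Let $s(t)$ be the argument of $\Omega$ with the larger slope in modulus. Since $k\ne k_2$, we have $|\dot s|\ge1/|l|$. Also $|l|\langle s\rangle\lesssim R\lesssim R_1$. Hence $|l|/R\lesssim R_1|\dot s|/(1+s^2)$. By lemma~\ref{sub}, the time integral of $\nu^{-1/3}|l|/R$ over this set is at most
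\[
C\nu^{-1/3}R_1\vartheta^{1/8}=C\nu^{-155/240}\le C\nu^{-13/20}.
\]
This is \eqref{A2}, and proposition~\ref{P1} is proved.

\section{The proof of theorem \ref{T2}}\label{s7}

\subsection{Scattering by the stationary branch}
For part (1) we take $x$-independent data. The solution then solves the two-dimensional system \eqref{zero}, which is well known to be globally regular.

\textit{Step 1: A periodic approximate solution.} The formulas of section~\ref{s3} also hold on $\mathbb T^2$. Fix a large integer $p$, and put
\[
\xi^*=(-p-1,p-1),\qquad \xi^j=(1,1)+j\xi^*,\qquad\text{so that }\xi^1=(-p,p).
\]
Let $I=\{0,1\}$ if $\kappa\ne1$, and $I=\mathbb Z$ if $\kappa=1$. All $\xi^j$ with $j\in I$ have the frequency $\omega^\circ=\Omega(1)$. Let $Z^1(t,\tau)$ be the real field $(v,\zeta)$ whose only amplitudes are
\[
\Gamma_+(\xi^j)=e^{i\omega^\circ t}a_j(\tau)\quad(j\in I),\qquad \Gamma_0(\xi^*)=p^{-N-1},
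\]
and their conjugates. We list its resonant self-interactions.

Two waves force at the time frequencies $0$ and $\pm2\omega^\circ$. The first resonates only with $\Gamma_0$, where \eqref{ww0} vanishes. The second does not resonate, because $\omega(\xi^i+\xi^j)=\omega^\circ+O(1/p)$. A wave and the stationary mode resonate exactly when the output $\xi^{j\pm1}$ has its index in $I$. This is because $\omega(\xi^{-1})$ and $\omega(\xi^2)$ differ from $\omega^\circ$ when $\kappa\ne1$.

So the resonant terms cancel if $da/d\tau=p^{-N-1}\mathsf Ka$, where $\mathsf K$ is a tridiagonal matrix given by \eqref{w0w}. Here $|d|=2p$, so $\|\mathsf K\|\lesssim1$ and $|\mathsf K_{10}|\asymp1$, uniformly in $p$. We take $a_j(0)=\delta_{j0}$. Then $a_j(\tau)$ decays faster than any power of $j$. At $\tau_1=c_2p^{N+1}$, with $c_2$ small, we have $|a_1(\tau_1)|\gtrsim1$.

The nonresonant phases are bounded below in terms of $p$. Dividing by them gives a smooth bounded corrector $Z^2(t,\tau)$. For small $\mathfrak a>0$, the field $Z^{\rm per}=(\mathfrak aZ^1+\mathfrak a^2Z^2)(t,\mathfrak at)$ then solves \eqref{zero} for $t\le t_1=\tau_1/\mathfrak a$, up to a residual $O_p(\mathfrak a^3+\nu\mathfrak a)$ in every $C^k$.

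\textit{Step 2: Localization.} Write $Z^{\rm per}$ as $v=\na^\perp\psi_1$, $\zeta=\na^\perp\psi_2+\M^{-1}\na\phi$. Let $\chi_\delta\in C_c^\infty(-1,1)$ take values in $[0,1]$ and equal $1$ on $[-1+\delta,1-\delta]$. Multiply the three potentials and the pressure by $\chi_\delta(y/L)$, where $L$ is large in terms of $p$ and $\delta$. This defines $Z^{\rm app}$ on $\mathbb R\times\mathbb T$.

Its residual is supported in $|y|\le L$. There it is bounded by
\[
C_p\big(\mathfrak a^3+\nu\mathfrak a+\mathfrak a^2\one_{\chi_\delta\ne1}+C_\delta\mathfrak a^2\lambda\big),\qquad
\lambda=\begin{cases}(\mathfrak aL)^{-1},&\kappa\ne1,\\ L^{-1},&\kappa=1.\end{cases}
\]
The gain for $\kappa=1$ has the following reason. The inviscid linear equations then read $\p_t\psi_1=-\alpha^2\psi_2$, $\p_t\psi_2=\psi_1$, $\p_t\phi=0$, and they commute with the cutoff.

Let $Z$ be the exact solution with the same data. We estimate $Z-Z^{\rm app}$ in the energy $\int|v|^2+\zeta\cdot\M\zeta$. Since $t_1\|\na Z^{\rm app}\|_{L^\infty}\le C_p$, Gr\"onwall's inequality gives
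\begin{equation}\label{err}
\|(Z-Z^{\rm app})(t_1)\|_{L^2}\le C_p\,\mathfrak aL^{1/2}\big(\mathfrak a+\nu/\mathfrak a+\delta^{1/2}+C_\delta\lambda\big).
\end{equation}
We impose $\mathfrak aL^{1/2}=c_1\ep$. A small $c_1$, independent of $p$ and $\delta$, makes the data at most $\ep$ in $H^{N+1}$. Then $\mathfrak a=c_1^2\lambda\ep^2$ if $\kappa\ne1$, and $\mathfrak a=c_1\lambda^{1/2}\ep$ if $\kappa=1$.

Given $p$, choose $\delta$, then $\lambda$, then $c$ small. This makes \eqref{err} an arbitrarily small multiple of $\ep$. The part of $Z^{\rm app}(t_1)$ with $l=p$ has $L^2$ norm $\gtrsim\ep$, uniformly in $p$. Hence $\|Z(t_1)\|_{H^s}\gtrsim p^s\ep$, and a large $p$ proves part (1).

\subsection{Parametric instability}
Suppose that part (2) fails. Then along a sequence with $\ep\to0$ and $\nu^{5/9}/\ep\to0$, all data of size at most $\ep$ give global solutions with $\sup_t\|W\|_{H^N}\le M\ep$.

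Put $\omega_b=\sqrt{B_\beta}$ and $\omega_a=\alpha-\omega_b$. Since $\kappa>2$, we have $\omega_b<\omega_a<\alpha$. So there is $s_0>0$ with $\Omega(s_0)=\omega_a$. Fix a real $\varphi\ne0$ with $\widehat\varphi\in C_c^\infty(-1,1)$, and a large $\Lambda$. Choose an integer $l$ with
\[
\mathfrak a:=\Lambda l^{-5/3}\in[c_1\ep/2,c_1\ep],\qquad\text{and put }t_0=s_0l .
\]
Then $l\to\infty$ and $\nu l^3\to0$. In steps 1--3, constants may depend on $M$ and $\Lambda$, and $t\le2t_0$.

The field $W^p$ given by $U^1=U^2=0$ and
\[
U^3+i\Theta=\mathfrak a\,e^{i\alpha t}e^{\nu\int_0^t\Delta_L}\big(e^{ix}\varphi(y)\big)
\]
is an exact solution. To $W^p(0)$ we add the real zero-mode wave with
\[
\Gamma_-(0,t_0+\eta,l)=\mathfrak a\,l^{-N}e^{is_0\Omega'(s_0)\eta}\widehat\varphi(\eta).
\]
These data have $\|W_{\rm in}\|_{H^N}\lesssim\mathfrak a$, $q_{\rm in}=0$ and $\|\Pi_{\rm in}\|_{H^N}\lesssim l\mathfrak a^2=o(\mathfrak a)$. So their size is at most $\ep$ for a small $c_1$ independent of $\Lambda$.

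\textit{Step 1: The $z$-average.} Write $W=\overline W+W'$, where the bar is the $z$-average. All $z$-frequencies lie in $l\mathbb Z$. So $\|W'\|_{L^2}\lesssim\ep l^{-N}$ and $\|W'\|_{H^2}\lesssim\ep l^{-2}$. The stress $\overline{U'\otimes W'}$ and its first two $\na_L$ derivatives are therefore $O(\ep^2l^{-2})$ in $L^2$.

The vorticity of $\overline U^h=(\overline U^1,\overline U^2)$ solves a transport-diffusion equation forced only by this stress. Hence it is $O(\ep^2/l)$ in $L^2$, and so is $\overline U^h_{\ne}$. The heat equation for $\overline U_0^1$ is forced by the stress and by the $x$-average of $\overline U^2$ times that vorticity. So $\overline U_0^1$ obeys the same bound, while $\overline U^2_0=0$.

The $L^2$ estimate for the third and fourth components of $\overline W-W^p$ now gives $O(\ep^3l+\ep^2/l)=O(\ep^2)$. Interpolation with $H^4$ yields $\|W-W^p\|_{H^2}\lesssim\ep^{3/2}$.

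\textit{Step 2: The equations at frequency $l$.} For fixed $k$, apply the formulas \eqref{amp} at the vector $(t_0+\eta-kt,l)$ to $\widehat W(t,k,t_0+\eta,l)/(\mathfrak al^{-N})$. Call the results $\Gamma^k_\sigma(t,\eta)$. On bounded $\eta$-intervals their $L^2$ norms are eventually at most $CM$, with $C$ independent of $\Lambda$ and of the interval. With $s_k=s_0-kt/l$, we have in $L^2_{\rm loc}(d\eta)$
\begin{equation}\label{chain}
\begin{aligned}
\big(\p_t-i\sigma\Omega(s_k+\eta/l)\big)\Gamma^k_\sigma={}&\frac kl\sum_{\sigma'}\mathsf r\,\Gamma^k_{\sigma'}
+\mathfrak al\,e^{-\nu t^3/3}\sum_{\pm,\sigma'}e^{\pm i\alpha t}\mathsf q_\pm\,\widehat\varphi*\Gamma^{k\mp1}_{\sigma'}+o(1/l).
\end{aligned}
\end{equation}
The coefficients $\mathsf r$ and $\mathsf q_\pm$ depend on the indices and are smooth functions of $t/l$. The first sum collects the linear terms of first order in $k/l$. The second is the interaction with $W^p$, whose coefficients are those of \eqref{zero}.

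The errors are as follows. The other linear terms are $O(l^{-2}+\nu l^2)$. Freezing $k$ and $\eta$ in the interaction costs $O(\mathfrak a)$. By step 1, the term quadratic in $W-W^p$ is $O(l\ep^{3/2})=O(l^{-3/2})$. All of these are $o(1/l)$.

Consider the equations for $\Gamma^0_-$ and $\Gamma^1_+$. Their mutual coupling has the phase $\pm(\Omega(s_1)-\omega_b)$, whose modulus is comparable to $(t-t_0)^2/l^2$. Every other off-diagonal term in these two equations has a phase bounded away from zero.

At $t=t_0$ the two wave vectors are $l(s_0,1)$ and $l(0,1)$, and the velocity of $W^p$ points along $(0,1)$. Add the two orders of interaction in \eqref{www}, and use $s_0^2(\alpha+\omega_a)=\alpha(\omega_a-\omega_b)/\omega_b$. The coupling coefficients in the equations for $\Gamma^0_-$ and $\Gamma^1_+$ are then, respectively,
\begin{equation}\label{coup}
\frac{i(\omega_a-\omega_b)}{4\langle s_0\rangle\omega_b}\qquad\text{and}\qquad-\frac{i(\omega_a-\omega_b)}{4\langle s_0\rangle\omega_a}.
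\end{equation}
Their product is a positive number, which we call $\beta_0^2$.

\textit{Step 3: The limit.} Put $X=e^{i\omega_at}\Gamma^0_-$, $Y=e^{-i\omega_bt}\Gamma^1_+$ and $t=t_0+l^{2/3}\tau$. By \eqref{chain}, each $e^{-i\sigma\int\Omega(s_k)dt}\Gamma^k_\sigma$ has time derivative $O(l^{-2/3})$.

Fix $\tau_0\ge1$ and work on $0\le t\le t_0-l^{2/3}\tau_0$. Remove the diagonal terms by an integrating factor, and integrate the other terms by parts once. The nonresonant terms give $O(l^{-1/3})$. The mutual coupling gives
\[
O(\tau_0^{-2})+O\Big(l^{-4/3}\int l^2(t_0-t)^{-2}dt\Big)=O(\tau_0^{-1}).
\]
By the choice of the data, $\|X-\widehat\varphi\|+\|Y\|\le C/\tau_0+o(1)$ at $\tau=-\tau_0$. Here the norm is that of $L^2$ on any bounded interval, and $C$ does not depend on the interval.

The functions $X$ and $Y$ are locally Lipschitz in $\tau$, uniformly along the sequence. So a subsequence converges weakly in $L^2_{\rm loc}$, locally uniformly in $\tau$. The nonresonant terms of \eqref{chain} oscillate and vanish in the limit. Take the inverse Fourier transform in $\eta$, and multiply $Y$ by a constant so that both coefficients \eqref{coup} become $\beta_0$. The limit is bounded by $CM$ in $L^2(\mathbb R)$ and satisfies
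\[
X'=\Lambda\beta_0\varphi Y,\qquad Y'=\tfrac i2\Omega''(0)\tau^2Y+\Lambda\beta_0\varphi X,\qquad (X,Y)\to(\varphi,0)\ \text{ in $L^2$ as }\tau\to-\infty .
\]

\textit{Step 4: Growth.} For almost every $y$, the difference $|X|^2-|Y|^2$ is constant in $\tau$, and so equals $\varphi^2$. Hence $\mathsf e=|X|^2+|Y|^2\ge\varphi^2$. The equations give
\[
\mathsf e''\ge\big(4\Lambda^2\beta_0^2\varphi^2-C\Lambda|\varphi|\tau^2\big)\mathsf e .
\]
Consider the set where $|\varphi|\ge\frac12\max|\varphi|$. There $\mathsf e''\gtrsim\Lambda^2$ for $|\tau|\le1$, once $\Lambda$ is large. Therefore $\int(\mathsf e(1)+\mathsf e(-1))\,dy\gtrsim\Lambda^2$. The left side is at most $CM^2$ with $C$ independent of $\Lambda$. This contradiction proves part (2).

\appendix
\section{Two estimates for the dispersion relation}
In this appendix $\kappa\ne1$.

\begin{lem}\label{sub}
Uniformly in $|a|\le1$, $b\in\mathbb R$ and the signs, the set where $|\alpha\pm\Omega(s)\pm\Omega(as+b)|\le\vartheta$ has measure $O(\vartheta^{1/8})$ with respect to $ds/(1+s^2)$.
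\end{lem}
\begin{proof}
Let $F(s)$ be the product of the four choices of signs. It is analytic, and it is not identically zero, even for $b=\pm\infty$. Indeed, if $a\ne0$ and $b$ is finite, then $F(\infty)=-3\alpha^4$. Otherwise $\Omega(as+b)$ is constant and $\Omega(s)$ is not. By compactness in $(a,b)$, we get $\max_{[-1,1]}|F|\gtrsim1$.

The function
\[
P(s)=(1+s^2)^2\big(1+(as+b)^2\big)^2(1+b^2)^{-2}F(s)
\]
is a polynomial of degree at most $8$. It satisfies $\max_{[-1,1]}|P|\gtrsim1$ and $|P|\lesssim\langle s\rangle^8|F|$. With $s=\tan\phi$, we can write $\langle s\rangle^{-8}|P|=|\tilde P(e^{2i\phi})|$, where $\deg\tilde P\le8$. If $z_j$ are the roots of $\tilde P$, then $|\tilde P(z)|\gtrsim\prod_j\min(1,|z-z_j|)$ on the unit circle. So $|F|\lesssim\vartheta$ confines $e^{2i\phi}$ to at most eight arcs of length $O(\vartheta^{1/8})$.
\end{proof}

\begin{lem}\label{str}
Consider zero-mode triads with fixed $l_1,l_2$. Suppose that the member $j$, which may be the output, has $\sigma_jl_j\ne0$. Then for $f,f_1,f_2\ge0$,
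\[
\iint_{|\Psi|\le\vartheta}\rho_j^{-1}f_1(\eta_1)f_2(\eta_2)f(\eta_1+\eta_2)\,d\eta_1d\eta_2\lesssim\vartheta^{1/6}\|f_1\|_{L^2}\|f_2\|_{L^2}\|f\|_{L^2}.
\]
\end{lem}
\begin{proof}
We have $\Omega''(0)\ne0$, $|\Omega''|\asymp s^{-4}$ at infinity, and
\[
\frac{s\Omega''}{\Omega'}=1-\frac{3s^2}{1+s^2}-\frac{\alpha^2s^2}{\alpha^2s^2+B_\beta}.
\]
The right side has a negative derivative for $s>0$, so the zeros of $\Omega''$ are simple.

Apply van der Corput's lemma to $\int e^{i(ys+t\Omega(s))}(1+s^2)^{-1}ds$. A bounded interval contributes $O(|t|^{-1/3})$. A large dyadic piece $|s|\sim S$ contributes $O(\min(S^{-1},|t|^{-1/2}))=O(S^{-1/3}|t|^{-1/3})$. So the integral is $O(|t|^{-1/3})$. By the $TT^*$ argument, for $l\ne0$,
\[
\Big\|\int e^{i(y\eta\pm t\omega)}\rho^{-1}f\,d\eta\Big\|_{L^2(|t|\le1/\vartheta;L^\infty_y)}\lesssim\vartheta^{-1/3}\|f\|_{L^2}.
\]
Finally, $\one_{|\Psi|\le\vartheta}\lesssim\vartheta\int(1-\vartheta|t|)_+e^{it\Psi}dt$. Insert this, pass to physical space, and put the other two factors in $L^\infty_tL^2_y$. The resulting constant is $\vartheta\cdot\vartheta^{-1/2}\cdot\vartheta^{-1/3}=\vartheta^{1/6}$.
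\end{proof}

\end{document}
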